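\documentclass[letterpaper, 11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
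\newcommand{\supp}{\operatorname{supp}}
\newcommand{\opp}{\operatorname{i}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Gam}{\boldsymbol{\Gamma}}
\newcommand{\ba}{\backslash}

\title[Patterson--Sullivan measures and Weyl--Berry asymptotics]{Patterson--Sullivan measures and Weyl--Berry~asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Patterson--Sullivan measures occur as the second term in Weyl's law. For a geometrically finite Kleinian group whose limit set in $\R^n$ has dimension $\delta>n-1$, we prove a two-term asymptotic formula, with second term of order $\la^{\delta/2}$, for the Dirichlet eigenvalues of the complementary domains. The missing eigenfunctions equidistribute to the Patterson--Sullivan measure. This gives the Weyl--Berry asymptotics for every quasi-Fuchsian Jordan domain other than a round disc. In higher rank, we treat all relatively Anosov surface groups in $\SL(3,\R)$ with non-rectifiable limit curve. We prove that a non-symmetric Patterson--Sullivan measure is the Riemannian Minkowski content of the curve, and that the Weyl--Berry formula holds with a universal constant. Both results cover groups for which the Hausdorff measures of Sullivan and Kim--Oh vanish. They rest on a Tauberian theorem, valid for general fractal domains, which converts two-term heat asymptotics into two-term eigenvalue asymptotics.
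\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Patterson--Sullivan measure is built from an orbit of a discrete group, and one would like to recover it from the geometry of the limit set alone. For a geometrically finite Kleinian group of critical exponent $\delta$, Sullivan \cite{Sul84} identified it with the Hausdorff measure when all cusps have rank at most $\delta$, and with the packing measure when all cusps have rank at least $\delta$. In the remaining case no doubling gauge gives such a description \cite{Sim}.

Dey--Kim--Oh \cite{DKO} and Kim--Oh \cite{KO} carried the Hausdorff measure description to Anosov and relatively Morse groups, using a quasi-metric adapted to a linear form $\psi$. Kim--Oh also determined when it fails. For a Zariski dense group, the Hausdorff measure vanishes if a cusp grows too quickly or if $\psi$ is not symmetric \cite[Proposition 9.4]{KO}.

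In this paper we give a description of another kind. It uses only the Riemannian metric, and in the situations we treat it survives both obstructions: the Patterson--Sullivan measure is the second term in Weyl's law for the complement of the limit set. We first recall the spectral problem.

Let $\Om$ be a bounded open subset of $\R^n$ or of a closed Riemannian $n$-manifold. Let $\la_1\le\la_2\le\cdots$ be its Dirichlet eigenvalues, with orthonormal eigenfunctions $u_j$, and set
\[
N_\Om(\la):=\#\{j:\la_j\le\la\},\qquad e_\Om(z,\la):=\sum_{\la_j\le\la}u_j(z)^2 .
\]
Write $|\cdot|$ for volume and $W_n:=(2\pi)^{-n}|B^n|$. Weyl's law states that $N_\Om(\la)\sim W_n|\Om|\la^{n/2}$. Berry \cite{Ber} conjectured that a fractal boundary of dimension $s$ produces a second term of order $\la^{s/2}$. Brossard--Carmona \cite{BC} showed that the relevant dimension is that of Minkowski, and Lapidus proved the corresponding upper bound.

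\begin{theorem}[\cite{Lap91}]
Let $\Om\subset\R^n$ be bounded and open, and let $n-1<s<n$. If
\begin{equation}\label{tube}
|\{z\in\Om:d(z,\partial\Om)<r\}|\ll r^{n-s}\qquad(r>0),
\end{equation}
then $N_\Om(\la)=W_n|\Om|\la^{n/2}+O(\la^{s/2})$.
\end{theorem}

The modified Weyl--Berry conjecture \cite{Lap91} predicted that, for a Minkowski measurable boundary, the remainder is asymptotic to a universal constant times the Minkowski content times $\la^{s/2}$. This is true for $n=1$ \cite{LP93} and false in general for $n\ge2$ \cite{LP96}. A two-term law is nevertheless expected for boundaries with a non-lattice self-similar structure \cite{Lap93}. Such laws are known for disjoint unions of similar pieces and for specially designed domains; see \cite{FV,LP96,LV,MV}. For domains like the von Koch snowflake, the precise results we know of concern the heat equation \cite{FLV}. We are not aware of an earlier two-term law for $N_\Om$ when $\Om$ is a Jordan domain whose boundary is fractal at every point.

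To record where the eigenfunctions are missing, we define the signed measure
\[
d\mathfrak m_{\Om,\la}(z):=\bigl(W_n\la^{n/2}-e_\Om(z,\la)\bigr)\,dz\quad\text{on }\Om .
\]
Its total mass is $W_n|\Om|\la^{n/2}-N_\Om(\la)$. Weak convergence below is tested against $C(\overline\Om)$.

\subsection*{Geometrically finite groups}
Let $\Ga<\Isom^+(\H^{n+1})$ be non-elementary and geometrically finite, with critical exponent $\delta$ and limit set $\La\subset\R^n\subset\mathbb S^n=\R^n\cup\{\infty\}$. Let $\nu$ be its Patterson--Sullivan measure in the Euclidean normalization. This is the probability measure on $\La$ with $\nu(\ga E)=\int_E|\ga'|^\delta\,d\nu$ for all $\ga\in\Ga$.

\begin{theorem}[Weyl--Berry law]\label{thm.klein}
Suppose that $\delta>n-1$. Let $U$ be a non-empty $\Ga$-invariant union of components of $\mathbb S^n-\La$, let $B\subset\R^n$ be an open ball containing $\La$, and set $\Om:=U\cap B$. Then there exists $c>0$ such that
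\[
\la^{-\delta/2}\,\mathfrak m_{\Om,\la}\to c\,\nu\quad\text{weakly as }\la\to\infty .
\]
In particular,
\[
N_\Om(\la)=W_n|\Om|\la^{n/2}-c\,\la^{\delta/2}+o(\la^{\delta/2}).
\]
\end{theorem}

There is no restriction on the cusps. For instance, if $n=2$ and $\Ga$ has cusps of both ranks, then $1<\delta<2$. The theorem applies, although $\nu$ is neither a Hausdorff nor a packing measure.

The limit set of a finitely generated quasi-Fuchsian group is a circle or has dimension greater than one \cite{Bow,BJ}. We therefore obtain:

\begin{corollary}
Let $\Om\subset\R^2$ be a Jordan domain, other than a round disc, bounded by the limit set of a finitely generated quasi-Fuchsian group. Let $\delta$ be the Hausdorff dimension of $\partial\Om$. Then, for some $c>0$,
\[
N_\Om(\la)=\frac{|\Om|}{4\pi}\la-c\,\la^{\delta/2}+o(\la^{\delta/2}).
\]
\end{corollary}

\subsection*{Relatively Anosov groups}
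Let $\Ga<\SL(3,\R)$ be the image of a torsion-free lattice of $\PSL(2,\R)$ under a faithful representation which is Anosov relative to the cusp subgroups. Uniform lattices are allowed, and then $\Ga$ is Anosov. The limit set $\La\subset\RP$ is a Jordan curve. We give $\RP$ the round metric of curvature one and write $\La_\e$ for the $\e$-neighborhood of $\La$.

Let $\mu=(\mu_1,\mu_2,\mu_3)$ be the Cartan projection, let $\alpha_1,\alpha_2$ be the simple roots, and set $\rho:=\alpha_1+\alpha_2$. For a linear form $\psi$, let $\delta_\psi(\Ga)$ be the critical exponent of $\sum_{\ga}e^{-t\psi(\mu(\ga))}$. We write $\Gam$ for Euler's Gamma function and $\zeta$ for Riemann's zeta function.

\begin{theorem}[Minkowski content and Weyl--Berry law]\label{thm.anosov}
Suppose that $\La$ has infinite length. Then there is a unique $s\in(1,2)$ such that
\[
\psi:=\alpha_1+(s-1)\rho\quad\text{satisfies}\quad\delta_\psi(\Ga)=1 .
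\]
Let $\nu$ be the $(\Ga,\psi)$-Patterson--Sullivan measure, viewed on $\La$.
\begin{enumerate}
\item There exists $\cM\in(0,\infty)$ such that $\e^{s-2}\vol|_{\La_\e}\to\cM\,\nu$ weakly as $\e\to0$.
\item For $\Om:=\RP-\La$, we have $\la^{-s/2}\mathfrak m_{\Om,\la}\to C_s\cM\,\nu$ weakly as $\la\to\infty$, where
\[
C_s:=2^{s-3}\pi^{\frac12-s}(s-2)\zeta(s-1)\frac{\Gam(\frac{s+1}2)}{\Gam(1+\frac s2)}>0 .
\]
In particular, $N_\Om(\la)=\frac12\la-C_s\cM\la^{s/2}+o(\la^{s/2})$.
\end{enumerate}
\end{theorem}

Thus these domains satisfy the modified Weyl--Berry conjecture in its original form, with a constant depending only on $s$. The form $\psi=s\alpha_1+(s-1)\alpha_2$ is never symmetric. For Zariski dense $\Ga$, its Hausdorff measure in the sense of \cite{KO} is therefore zero, whereas (1) recovers $\nu$ from the curve and the round metric.

\begin{example}
We will see that $\La$ has infinite length if and only if it is not a projective line and $\delta_{\alpha_1}(\Ga)>1$. The inequality holds in the following cases.
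\begin{enumerate}
\item Let $j$ be a cocompact Fuchsian representation into $\SL(2,\R)$. Then $\delta_{\alpha_1}=2$ for $j\oplus1$. By continuity of the exponent \cite{BCLS}, the inequality holds for all nearby representations. These were studied by Barbot \cite{Bar}.
\item Suppose that a cusp subgroup $\mathsf P$ is generated by a matrix with a Jordan block of size two. Then $1=\delta_{\alpha_1}(\mathsf P)<\delta_{\alpha_1}(\Ga)$ by \cite{CZZ}. This covers the Pappus curves of Schwartz \cite{Sch}, which are limit sets of relatively Anosov groups \cite{ZZ2}.
\end{enumerate}
\end{example}

\begin{remark}
Li--Pan--Xu \cite{LPX} proved that $s$ is the Hausdorff dimension of $\La$ when $\Ga$ is Zariski dense and Anosov; we do not use this. For conformal limit sets, the use of renewal theory to obtain covering asymptotics and Minkowski contents goes back to Lalley \cite{Lal}; see also \cite{KK}. The curves in Theorem \ref{thm.anosov} are locally self-affine rather than self-similar.
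\end{remark}

\subsection*{From heat to eigenvalues}
Let $M$ be $\R^n$ or a closed Riemannian $n$-manifold. For an open set $\Om\subset M$, let $p_\Om(z,t)$ be the diagonal of its Dirichlet heat kernel. Both theorems are deduced from the following statement, which involves no group.

\begin{theorem}[Tauberian theorem]\label{thm.tauber}
Let $\Om\subsetneq M$ be a bounded open set satisfying \eqref{tube} for some $n-1<s<n$. Let $\varphi\ge0$ be a bounded Borel function on $\Om$. If
\[
\lim_{t\to0}t^{s/2}\int_\Om\varphi(z)\bigl(p_M(z,t)-p_\Om(z,t)\bigr)\,dz=A,
\]
then
\[
\lim_{\la\to\infty}\la^{-s/2}\,\mathfrak m_{\Om,\la}(\varphi)=\frac{A}{\Gam(1+s/2)} .
\]
\end{theorem}

Karamata's theorem does not apply here, because the remainder is not monotone. We show that it is monotone up to a negligible error. Away from the boundary, the classical interior estimate for the spectral function \cite{See,Saf} makes the remainder small. Near the boundary, the spectral function increases with $\la$, and the volume is small enough that the Weyl term hardly varies. For Lipschitz domains, Frank--Larson \cite{FL} used Tauberian arguments to obtain two-term asymptotics for Riesz means of positive order. It is the inequality $s>n-1$ that lets us reach the counting function itself.

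The heat asymptotics in rank one follow from the equidistribution of expanding horospheres \cite{Rob,OS} and a covering estimate in the cusps. In higher rank, $\La$ looks like a family of parallel lines at small scales. We count the gaps between these lines using a mixing flow whose time is measured by $\rho$ and whose invariant measure is determined by $\psi$. We do not obtain error rates, and we do not treat other higher-rank groups.

\section{Preliminaries}

We write $a\ll b$ if $a\le Cb$ for a constant $C$ independent of the variables under consideration, and $a\asymp b$ if $a\ll b\ll a$. A continuum is a non-empty compact connected set.

\subsection*{Heat kernels}
For an open set $\Om\subset M$ and $z\in\Om$, we have
\begin{equation}\label{loop}
p_M(z,t)-p_\Om(z,t)=p_M(z,t)\,\mathbb P(\text{the loop leaves }\Om),
\end{equation}
where the loop is the Brownian bridge from $z$ to $z$ of duration $t$, with generator $\Delta$. For $t\le1$, it leaves $B(z,r)$ with probability $O(e^{-r^2/Ct})$. Hence, if $\Om$ and $\Om'$ contain $z$ and agree in $B(z,r)$, then
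\begin{equation}\label{local}
|p_\Om(z,t)-p_{\Om'}(z,t)|\ll t^{-n/2}e^{-r^2/Ct}\qquad(t\le1).
\end{equation}
See \cite{Hsu} for these standard facts. The spectral function of $M$ satisfies
\begin{equation}\label{free}
e_M(z,\tau^2)=W_n\tau^n+O(\tau^{n-1})\qquad(\tau\ge1)
\end{equation}
uniformly in $z$. This is elementary for $\R^n$ and $\RP$, and is due to H\"ormander \cite{Hor} in general.

\subsection*{The Wiener--Pitt theorem}
We use the following form of Wiener's theorem.

\begin{theorem}[{\cite[Chapter II]{Kor}}]\label{thm.pitt}
Let $k\in L^1(\R)$ have nowhere vanishing Fourier transform. Let $h$ be a bounded real measurable function such that
\[
\limsup_{\eta\to0}\ \limsup_{u\to\infty}\ \sup_{0\le v\le\eta}\bigl(h(u+v)-h(u)\bigr)\le0 .
\]
If $k*h(u)\to a\int k$ as $u\to\infty$, then $h(u)\to a$.
\end{theorem}

\section{The Tauberian theorem}

In this section we prove Theorem \ref{thm.tauber}. For $z\in\Om$, set $r(z):=\min\{1,d(z,\partial\Om)\}$. We include a proof of the interior estimate, since the boundary of $\Om$ is arbitrary.

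\begin{lemma}\label{lem.interior}
For all $z\in\Om$ and $\tau\ge1$,
\[
|e_M(z,\tau^2)-e_\Om(z,\tau^2)|\ll\min\{\tau^n,\ \tau^{n-1}/r(z)\}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $e_\Om(z,\tau^2)\le e\,p_\Om(z,\tau^{-2})\le e\,p_M(z,\tau^{-2})$. So assume that $r:=r(z)\ge1/\tau$.

Let $\sigma_\Om$ be the even measure on $\R$ with $\sigma_\Om([-u,u])=e_\Om(z,u^2)$, and define $\sigma_M$ in the same way. Their Fourier transforms are the values at $(z,z)$ of the two wave kernels $\cos(t\sqrt{-\Delta})$. By finite propagation speed, these agree for $|t|<r$.

Choose an even Schwartz function $\chi\ge0$, positive on $[-1,1]$, with $\int\chi=1$ and $\supp\hat\chi\subset(-1,1)$. Set $\chi_r(u):=r\chi(ru)$. Then
\[
\chi_r*\sigma_\Om(u)=\chi_r*\sigma_M(u)\ll(|u|+1/r)^{n-1},
\]
where the bound follows from \eqref{free}. Hence both measures give mass $O(r^{-1}(|u|+1/r)^{n-1})$ to $[u-1/r,u+1/r]$. Moreover,
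\[
|\mathbf 1_{[-\tau,\tau]}-\chi_r*\mathbf 1_{[-\tau,\tau]}|(u)\ll\bigl(1+r\bigl||u|-\tau\bigr|\bigr)^{-n-1}.
\]
Replacing $\mathbf 1_{[-\tau,\tau]}$ by its convolution with $\chi_r$ therefore changes either integral by $O(\tau^{n-1}/r)$. After this replacement the two integrals are equal.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.tauber}}
Set
\[
R(\tau):=\int_\Om\varphi(z)\bigl(e_M(z,\tau^2)-e_\Om(z,\tau^2)\bigr)\,dz .
\]
By \eqref{free}, $R(\tau)=\mathfrak m_{\Om,\tau^2}(\varphi)+o(\tau^s)$. Since $s>n-1$, a dyadic decomposition and \eqref{tube} give
\begin{equation}\label{far}
\int_{\{r(z)\ge a\}}\frac{dz}{r(z)}\ll a^{n-1-s}\qquad(0<a\le1).
\end{equation}
Taking $a=1/\tau$ and using Lemma \ref{lem.interior}, we get $|R(\tau)|\ll\tau^s$ for $\tau\ge1$.

Now let $0<\eta<1$ and $1/\eta\le\tau\le\tau'\le(1+\eta)\tau$. Put $a:=1/(\eta\tau)$. On $\{r\ge a\}$ we apply Lemma \ref{lem.interior} at both $\tau$ and $\tau'$. On $\{r<a\}$ we use that $e_\Om(z,\cdot)$ is non-decreasing, together with \eqref{free}. This gives
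\begin{equation}\label{oneside}
R(\tau')-R(\tau)\le C\tau^{n-1}a^{n-1-s}+C(\eta\tau^n+\tau^{n-1})a^{n-s}\le C'\eta^{s-n+1}\tau^s .
\end{equation}

Define $h(u):=e^{-su}R(e^u)$ for $u\ge0$ and $h(u):=0$ for $u<0$. Then $h$ is bounded. By \eqref{oneside} and $s-n+1>0$, it satisfies the one-sided condition in Theorem \ref{thm.pitt}. Integration by parts gives
\[
\int_\Om\varphi\,(p_M-p_\Om)(z,t)\,dz=\int_0^\infty2t\tau e^{-t\tau^2}R(\tau)\,d\tau .
\]
The range $\tau\le1$ contributes $O(t)$. Putting $t=e^{-2u}$, the hypothesis becomes
\[
k*h(u)\to A,\qquad\text{where }k(w):=2\exp\bigl(-(s+2)w-e^{-2w}\bigr).
\]
Since $\hat k(\xi)=\Gam\bigl(1+\frac{s+\sqrt{-1}\,\xi}2\bigr)$ never vanishes, Theorem \ref{thm.pitt} gives $h(u)\to A/\Gam(1+s/2)$.
\qed

\section{Geometrically finite groups}

Let $\Ga$, $U$ and $\Om$ be as in Theorem \ref{thm.klein}. Passing to a subgroup of finite index, we assume that $\Ga$ is torsion-free. We work in the upper half-space and fix a point $o$ in the convex hull of $\La$.

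We use the following facts from \cite{Sul79,Sul84,Bowd}. The Hausdorff dimension of $\La$ is $\delta$, and $\delta<n$ since $\La\ne\mathbb S^n$. Every cusp has rank $k<2\delta$. The Bowen--Margulis--Sullivan measure $m^{\rm BMS}$ is finite. Finally, $\#\{\ga:d(o,\ga o)\le T\}\ll e^{\delta T}$.

\begin{proposition}\label{prop.heatklein}
There exists $A>0$ such that, for every $\varphi\in C_c(\R^n)$,
\[
\lim_{t\to0}t^{\delta/2}\int_\Om\varphi\,(p_{\R^n}-p_\Om)(z,t)\,dz=A\,\nu(\varphi).
\]
\end{proposition}

We begin with a covering estimate, in the spirit of \cite{SV,SU}.

\begin{lemma}\label{lem.coverklein}
There exists $\kappa>0$ such that, for all $0<\e\le1$ and $R\ge0$, the set
\[
\La(\e,R):=\{\xi\in\La:d((\xi,\e),\Ga o)\ge R\}
\]
can be covered by $O(e^{-\kappa R}\e^{-\delta})$ balls of radius $\e$. In particular, $|\La_\e|\ll\e^{n-\delta}$.
\end{lemma}

\begin{proof}
Set $T:=\log(1/\e)$ and take an $\e$-separated subset of $\La(\e,R)$. The corresponding points $p=(\xi,\e)$ are uniformly separated in $\H^{n+1}$. They satisfy $d(o,p)=T+O(1)$ and lie in a fixed convex neighborhood $\mathcal C$ of the convex hull. We must count them.

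Choose a $\Ga$-invariant family of disjoint cusp horoballs, not containing $o$, whose complement in $\mathcal C$ is cocompact. Points $p$ outside the horoballs occur only if $R\ll1$, and there are $O(e^{\delta T})$ of them.

Suppose that $p$ lies in a horoball $H$. The segment $[o,p]$ enters $H$ within bounded distance of some $\ga o$. Then $\ga^{-1}H$ belongs to a fixed finite set of horoballs. With $j:=\lfloor d(\ga o,p)\rfloor$, we have
\[
j\ge R-1\quad\text{and}\quad d(o,\ga o)\le T-j+O(1).
\]
Move the center of $\ga^{-1}H$ to $\infty$, and let $k$ be its rank. Then $\mathcal C\cap\ga^{-1}H$ lies within bounded distance of a vertical half-space over a $k$-plane. A point $(w,y)$ of it with $y\asymp e^l$ and within distance $j+1$ of $o$ satisfies $0\le l\le j+O(1)$ and $|w|\ll e^{(j+l)/2}$. A separated set contains $O(e^{k(j-l)/2})$ such points for each $l$, hence $O(e^{kj/2})$ in all. If $k$ now denotes the maximal rank, the number of points $p$ in horoballs is
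\[
\ll\sum_{j\ge R-1}e^{\delta(T-j)}e^{kj/2}\ll e^{\delta T}e^{-(\delta-k/2)R}.\qedhere
\]
\end{proof}

For $z\in\R^n$, let $v_{z,\e}$ be the downward unit vector at $(z,\e)$. Write $v^\pm$ for the forward and backward endpoints of a unit vector $v$. The Burger--Roblin measure $m^{\rm BR}$ is a Radon measure on $\Ga\ba T^1\H^{n+1}$ with support $\{v:v^-\in\La\}$.

\begin{theorem}[\cite{Rob}, \cite{OS}]\label{thm.OS}
For $\Psi\in C_c(\Ga\ba T^1\H^{n+1})$ and $\varphi\in C_c(\R^n)$, and with compatible normalizations,
\[
\lim_{\e\to0}\e^{\delta-n}\int\varphi(z)\Psi(v_{z,\e})\,dz=\frac{m^{\rm BR}(\Psi)}{|m^{\rm BMS}|}\,\nu(\varphi).
\]
\end{theorem}

Given $v$, choose an orientation-preserving isometry $g$ with $gv=v_{0,1}$. Define
\[
D(v):=d_{\R^n}(0,g\La\cap\R^n),\qquad
F(v):=\begin{cases}(p_{\R^n}-p_{gU\cap\R^n})(0,1)&\text{if }v^+\in U,\\0&\text{otherwise.}\end{cases}
\]
Since $g$ is unique up to a rotation, these are well-defined $\Ga$-invariant functions. The function $D$ is continuous, and $0\le F\ll e^{-D^2/C}$ by \eqref{local}. By scaling,
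\begin{equation}\label{scale}
D(v_{z,\e})=\frac{d(z,\La)}{\e},\qquad F(v_{z,\e})=\e^n\,\mathbf 1_U(z)\,(p_{\R^n}-p_{U\cap\R^n})(z,\e^2).
\end{equation}

\begin{lemma}\label{lem.mosco}
The function $F$ is continuous on $\{v:v^+\notin\La\}$ and positive on $\{v:v^+\in U\}$.
\end{lemma}

\begin{proof}
Since $\delta>n-1$, the set $g\La$ has positive capacity. The Brownian loop therefore meets it with positive probability, and positivity follows from \eqref{loop}.

For continuity, let $V:=gU$ contain $0$, and let $h_i\to\mathrm{id}$ be M\"obius maps. Set $V_i:=h_iV\cap\R^n$ and $V_\infty:=V\cap\R^n$. Every compact subset of $V_\infty$ lies in $V_i$ for large $i$. Conversely, suppose that $u_i\in H^1_0(V_i)$ converge weakly to $u$ in $H^1(\R^n)$, and let $\chi\in C_c^\infty(\R^n)$. For large $i$, the functions $(\chi u_i)\circ h_i$ lie in $H^1_0(V_\infty)$, and they converge weakly to $\chi u$. Hence $u\in H^1_0(V_\infty)$.

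Thus the Dirichlet forms converge in the sense of Mosco, and so the heat semigroups converge strongly \cite{Mos}. The heat kernels are bounded by the free one and solve the heat equation in each variable. They are therefore equicontinuous near $(0,0)$ at time $1$, and $p_{V_i}(0,1)\to p_{V_\infty}(0,1)$.
\end{proof}

\subsection*{Proof of Proposition \ref{prop.heatklein}}
By \eqref{local}, replacing $\Om$ by $U\cap\R^n$ changes the integral by $O(t^{-(n-1)/2})=o(t^{-\delta/2})$. By \eqref{scale}, with $t=\e^2$, we must find the limit of
\begin{equation}\label{Fint}
\e^{\delta-n}\int\varphi(z)F(v_{z,\e})\,dz .
\end{equation}

For $0<a<1$ and $R>0$, let $\cK$ be the set of vectors with $a\le D(v)\le1/a$ that are based within distance $R$ of $\Ga o$. Modulo $\Ga$, this is a compact subset of $\{v^+\notin\La\}$. We estimate the part of \eqref{Fint} where $v_{z,\e}\notin\cK$, using Lemma \ref{lem.coverklein}.

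The region $D<a$ contributes $O(a^{n-\delta})$. The region $D>1/a$ contributes
\[
O\Bigl(\sum_{2^{j+1}\ge1/a}2^{j(n-\delta)}e^{-4^j/C}\Bigr).
\]
In the remaining region, $z$ lies within $\e/a$ of $\La(\e,R-C_a)$, where $C_a$ depends only on $a$. This contributes $O(a^{-n}e^{-\kappa(R-C_a)})$. Choosing $a$ small and then $R$ large makes all three terms as small as we wish, uniformly in $\e$.

Let $0\le\chi\le1$ be continuous, with compact support in $\Ga\ba\{v^+\notin\La\}$, and equal to $1$ on $\cK$. By Lemma \ref{lem.mosco}, Theorem \ref{thm.OS} applies to $\chi F$. Hence \eqref{Fint} converges to $A\nu(\varphi)$, where
\[
A:=\sup_\chi\frac{m^{\rm BR}(\chi F)}{|m^{\rm BMS}|}<\infty .
\]
Finally, $F$ is positive near any vector with $v^-\in\La$ and $v^+\in U$. Thus $A>0$.
\qed

\subsection*{Proof of Theorem \ref{thm.klein}}
Since $\partial\Om\subset\La\cup\partial B$, Lemma \ref{lem.coverklein} gives \eqref{tube} with $s=\delta$. Apply Theorem \ref{thm.tauber} and Proposition \ref{prop.heatklein} to the positive and negative parts of a test function. This proves the theorem with $c=A/\Gam(1+\delta/2)$.
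\qed

\section{Covers of limit curves}\label{sec.covers}

For the rest of the paper, let $\Ga<\SL(3,\R)$ be as described before Theorem \ref{thm.anosov}. We identify $\Ga$ with the Fuchsian lattice and $\La$ with $\partial\H^2$. The limit flag at $x\in\La$ consists of $x$ and a projective line $\ell_x$ through it. Transversality says that $\ell_x\cap\La=\{x\}$. Let $\hat x$ be a unit vector representing $x$, and let $\hat\ell_x$ be a unit covector defining $\ell_x$. The opposition involution is denoted by $\opp$.

By Zhu--Zimmer \cite{ZZ1,ZZ2}, $\Ga$ is relatively Morse with Gromov model $\H^2$; see \cite[Example 1.6]{KO}. Let $f$ be a Morse embedding which sends a point $o\in\H^2$ to the basepoint of the symmetric space. Write $\mu(p,q):=\mu(f(p)^{-1}f(q))$. Let $O_R(o,p)\subset\La$ be the arc of endpoints of rays from $o$ that meet the closed ball of radius $R$ about $p$. We use three properties.

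First, by the definition of a Morse embedding, for $i=1,2$,
\begin{equation}\label{M1}
C^{-1}d(p,q)-C\le\alpha_i(\mu(p,q))\le Cd(p,q)+C .
\end{equation}
Second, if $q$ is within bounded distance of $[p,p']$, then by \cite[Lemma 4.5]{KO},
\begin{equation}\label{M2}
\mu(p,p')=\mu(p,q)+\mu(q,p')+O(1).
\end{equation}
Third, if $x\in O_R(o,p)$ and $g\in\SL(3,\R)$ represents $f(p)$, then by \cite[Lemma 6.5]{KO},
\begin{equation}\label{M3}
\|g^{-1}\hat x\|\asymp e^{-\mu_1(o,p)},\qquad\|g^{-1}\hat\ell_x\|\asymp e^{\mu_3(o,p)},
\end{equation}
with constants depending on $R$. Here $g^{-1}\hat\ell_x=\hat\ell_x\circ g$.

Let $\psi\ne0$ be a non-negative combination of $\alpha_1$ and $\alpha_2$ with $\delta_\psi(\Ga)=1$. By \cite{CZZ}, there is a unique $(\Ga,\psi)$-Patterson--Sullivan measure $\nu$. It is atomless and has full support, and $\delta_\psi(\mathsf P)<1$ for every cusp subgroup $\mathsf P$. For large $R$, the shadow lemma \cite[Theorem 1.3]{KO} gives
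\begin{equation}\label{shadow}
\nu(O_R(o,\ga o))\asymp e^{-\psi(\mu(\ga))}.
\end{equation}

If $u$ generates $\mathsf P$, then $\mu(u^m)$ grows logarithmically by \eqref{M1}. So the eigenvalues of $u$ have modulus one, and $u$ has a Jordan block of size two or three. It follows that
\begin{equation}\label{cusp}
\mu(u^m)=(\log|m|)H_u+O(1),\quad H_u\in\{(1,0,-1),(2,0,-2)\}.
\end{equation}
The inequality $\delta_\psi(\mathsf P)<1$ says that $\psi(H_u)>1$.

\begin{lemma}\label{lem.count}
There exists $\kappa>0$ with the following property. Fix $C_0>0$. Let $T,R\ge0$, and let $\{p_i\}\subset\H^2$ be a $1$-separated set with $|\rho(\mu(o,p_i))-T|\le C_0$. Then
\[
\sum_{d(p_i,\Ga o)\ge R}e^{-\psi(\mu(o,p_i))}\ll e^{-\kappa R},
\]
with a constant independent of $T$, $R$ and $\{p_i\}$.
\end{lemma}

\begin{proof}
By \eqref{M1} and \eqref{M2}, the shadows of the orbit points with $\rho(\mu(\ga))$ in an interval of fixed length have bounded multiplicity. Hence \eqref{shadow} gives, uniformly in $T'$,
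\begin{equation}\label{window}
\sum_{\rho(\mu(\ga))=T'+O(1)}e^{-\psi(\mu(\ga))}\ll1 .
\end{equation}
This handles the points $p_i$ outside a fixed invariant family of cusp horoballs not containing $o$.

If $p_i$ lies in one of these horoballs, then $[o,p_i]$ enters it near some $\ga o$. The point $\ga^{-1}p_i$ then lies in one of finitely many horoballs $H$. Normalize $H=\{\operatorname{Im}z\ge1\}$, with stabilizer $\langle u\rangle$. Then $\ga^{-1}p_i$ is within bounded distance of a point
\[
q_{j,k}:=e^j(k+\sqrt{-1}),\qquad j\in\Z_{\ge0},\ k\in\Z,\quad j\ge R-O(1).
\]
Each pair $(\ga,q_{j,k})$ arises from boundedly many $i$, and $\mu(o,p_i)=\mu(\ga)+\mu(o,q_{j,k})+O(1)$. Summing first over $\ga$ by \eqref{window}, it remains to bound $\sum_{j\ge R-O(1)}\sum_ke^{-\psi(\mu(o,q_{j,k}))}$.

Set $v(h):=\mu(o,e^h\sqrt{-1})$ and $h:=j+\log(1+|k|)$. Up to bounded distance, $[o,q_{j,k}]$ ascends the imaginary axis to height $e^h$ and then descends a $\langle u\rangle$-translate of that axis to height $e^j$. By \eqref{M2},
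\[
\mu(o,q_{j,k})=v(h)+\opp\bigl(v(h)-v(j)\bigr)+O(1).
\]
Taking $j=0$ and comparing with \eqref{cusp}, we get $v(h)+\opp v(h)=hH_u+O(1)$ for all $h\ge0$. Therefore
\[
\mu(o,q_{j,k})=v(j)+\log(1+|k|)\,H_u+O(1).
\]
Since $\psi(H_u)>1$, the sum over $k$ is $O(e^{-\psi(v(j))})$. By \eqref{M1}, this decays exponentially in $j$.
\end{proof}

For small $\e>0$ and each $x\in\La$, choose a point $p(x)\in[o,x)$ with $\rho(\mu(o,p(x)))=\log(1/\e)+O(1)$. This is possible by \eqref{M1} and \eqref{M2}. Let $\{p_i\}$ be a maximal $1$-separated subset of these points, and set
\[
J_i:=O_2(o,p_i),\qquad a_i:=e^{-\alpha_1(\mu(o,p_i))}.
\]
The arcs $J_i$ cover $\La$. We call them the \emph{arcs of scale $\e$}.

\begin{lemma}\label{lem.shape}
For all $x,x'\in J_i$, we have $d(x,x')\ll a_i$ and $d(x',\ell_x)\ll\e$. Moreover, $\max_ia_i\to0$ and $\min_ia_i/\e\to\infty$ as $\e\to0$.
\end{lemma}

\begin{proof}
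Let $g$ represent $f(p_i)$, and write $\mu=\mu(g)$. By \eqref{M3},
\begin{align*}
\|\hat x\wedge\hat x'\|&\le\|{\wedge^2g}\|\,\|g^{-1}\hat x\|\,\|g^{-1}\hat x'\|\ll e^{\mu_2-\mu_1}=a_i,\\
|\hat\ell_x(\hat x')|&\le\|g^{-1}\hat\ell_x\|\,\|g^{-1}\hat x'\|\ll e^{\mu_3-\mu_1}\asymp\e .
\end{align*}
Since $a_i/\e\asymp e^{\alpha_2(\mu)}$, the last assertion follows from \eqref{M1}.
\end{proof}

\begin{corollary}\label{cor.length}
If $\La$ has infinite length, then $\delta_{\alpha_1}(\Ga)>1$.
\end{corollary}

\begin{proof}
Otherwise, apply Lemma \ref{lem.count} to $\psi=\delta_{\alpha_1}(\Ga)\,\alpha_1\le\alpha_1$. This gives $\sum_i\diam J_i\ll1$ at every scale, so $\La$ has finite length.
\end{proof}

From now on we assume only that $\La$ is not a line and that $\delta_{\alpha_1}(\Ga)>1$. By \eqref{M1}, the function $s\mapsto\delta_{\alpha_1+(s-1)\rho}(\Ga)$ is continuous on $[1,\infty)$ and decreases strictly to $0$. So there is a unique $s>1$ for which $\psi:=\alpha_1+(s-1)\rho$ has exponent one. We fix this $\psi$ and its measure $\nu$. Explicitly,
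\begin{equation}\label{conf}
\nu(\ga E)=\int_E\|\ga\hat x\|^{-(s+1)}\|\ga\hat\ell_x\|^{2-s}\,d\nu(x).
\end{equation}
Since $e^{-\psi(\mu(o,p_i))}\asymp a_i\e^{s-1}$, Lemmas \ref{lem.count} and \ref{lem.shape} give
\begin{equation}\label{arcs}
\sum_{d(p_i,\Ga o)\ge R}a_i\ll e^{-\kappa R}\e^{1-s},\qquad\#\{J_i\}=o(\e^{-s}),\qquad|\La_\e|\ll\e^{2-s}.
\end{equation}

\section{Equidistribution of unstable leaves}

For $y\in\La$, let $e$ be a non-zero vector in $y$, and let $\theta$ be a non-zero covector defining $\ell_y$. We call $(\theta,e)$ a \emph{chart at $y$} and put $\mathsf n:=\pm e\otimes\theta\in\operatorname{End}(\R^3)/\pm$. Let
\[
\cY:=\{(\mathsf n,x):\mathsf n\text{ comes from a chart at some }y\in\La,\ x\in\La-\{y\}\}.
\]
The group $\Ga$ acts on $\cY$, commuting with the flow $\phi_r(\mathsf n,x):=(e^{-r}\mathsf n,x)$.

Writing $\mathsf n=\pm e^{-t}\hat y\otimes\hat\ell_y$ gives coordinates $(y,x,t)$. We also use the coordinates $(y,x,b)$, where
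\[
b:=-\log|\hat\ell_x(\mathsf n\hat x)|=t+G(y,x),\qquad G(y,x):=-\log|\hat\ell_x(\hat y)\,\hat\ell_y(\hat x)| .
\]
Stable leaves are the level sets of $(x,b)$, and unstable leaves are the level sets of $(y,t)$. Under $\Ga$, the change in $b$ depends only on $x$, and the change in $t$ depends only on $y$. By \eqref{M3}, for $v=(y,x,t)$,
\begin{equation}\label{time}
\begin{aligned}
b(\ga^{-1}v)&=b(v)-\rho(\mu(\ga))+O(1)&&\text{if }x\in O_R(o,\ga o),\\
t(\ga^{-1}v)&=t(v)+\rho(\mu(\ga))+O(1)&&\text{if }y\in O_R(o,\ga o).
\end{aligned}
\end{equation}
If $v$ and $\ga^{-1}v$ lie in a fixed compact set, then the geodesic $(y,x)$ passes near both $o$ and $\ga o$. One of the two cases of \eqref{time} then applies and bounds $\ga$. Thus the action is proper.

For a chart $(\theta,e)$ at $y$, define a measure on $\La-\{y\}$ by
\[
d\nu_{\theta,e}(x):=|\theta(\hat x)|^{-(s+1)}|\hat\ell_x(e)|^{2-s}\,d\nu(x).
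\]
By \eqref{conf}, for $\ga\in\Ga$, $c\ne0$ and $\e>0$,
\begin{equation}\label{nuscale}
\ga_*\nu_{\theta,e}=\nu_{\ga\theta,\ga e},\qquad\nu_{c\theta,e/c}=|c|^{-3}\nu_{\theta,e},\qquad\nu_{\theta,\e e}=\e^{2-s}\nu_{\theta,e}.
\end{equation}
Let $\bar\nu$ be the $(\Ga,\psi\circ\opp)$-Patterson--Sullivan measure. Then
\[
dm:=d\nu_{\hat\ell_y,\hat y}(x)\,d\bar\nu(y)\,dt
\]
is invariant under $\Ga$ and under the flow, and it has full support. We use the same letter for the induced measure on $\Ga\ba\cY$.

\begin{proposition}\label{prop.equi}
The measure $m$ on $\Ga\ba\cY$ is finite; normalize it to have mass one. For every chart $(\theta,e)$ at $y$, every $F\in C_c(\Ga\ba\cY)$ and every $\varphi\in C_c(\La-\{y\})$,
\[
\lim_{\e\to0}\int\varphi(x)F(\e\mathsf n,x)\,d\nu_{\theta,e}(x)=m(F)\,\nu_{\theta,e}(\varphi).
\]
\end{proposition}

The time and the measure come from different linear forms, so we supply a proof. It follows the arguments of Dal'Bo--Otal--Peign\'e \cite{DOP} and Babillot \cite{Bab}.

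\begin{lemma}
The measure $m$ is finite on $\Ga\ba\cY$.
\end{lemma}

\begin{proof}
Since $\nu$ and $\bar\nu$ are atomless, almost every geodesic $(y,x)$ has non-parabolic endpoints. For a fixed large $R$, such a geodesic passes successively through balls $B(\ga_ko,R)$, $k\in\Z$, with $\ga_k^{-1}\ga_{k+1}\in S$. Here $S$ is the union of a finite set and of finitely many sets $g\langle u\rangle g'$, with $g,g'\in\Ga$ and $u$ parabolic. The latter sets account for the crossings of cusp horoballs.

By \eqref{time}, the corresponding flow line is covered by the segments running from $b\circ\ga_k^{-1}=0$ to $b\circ\ga_{k+1}^{-1}=0$. These have length at most $\rho(\mu(\ga_k^{-1}\ga_{k+1}))+O(1)$. For $h\in S$, the geodesics passing through $B(o,R)$ and then $B(ho,R)$ have transverse measure $O(e^{-\psi(\mu(h))})$ by \eqref{shadow}. Hence
\[
m(\Ga\ba\cY)\ll\sum_{h\in S}\bigl(1+\rho(\mu(h))\bigr)e^{-\psi(\mu(h))}.
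\]
This is finite by \eqref{cusp}, since $\psi(H_u)>1$.
\end{proof}

\begin{lemma}\label{lem.contract}
Let $F\in C_c(\Ga\ba\cY)$, and let $\cK\subset\cY$ be compact. Then $F(\phi_rv)-F(\phi_rv')\to0$ as $r\to+\infty$, uniformly for $v,v'\in\cK$ on a common stable leaf. The same holds for unstable leaves as $r\to-\infty$.
\end{lemma}

\begin{proof}
Suppose that the first assertion fails along $v_k,v_k'$ and $r_k\to\infty$. Pass to a subsequence, exchanging $v_k$ and $v_k'$ if necessary. We may then assume that $v_k$, $v_k'$ and $\ga_k^{-1}\phi_{r_k}v_k$ converge for some $\ga_k\in\Ga$.

By \eqref{time}, $\ga_ko$ tends to the limit of the common forward endpoints. The backward endpoints $y_k$ and $y_k'$ stay away from this limit. So $\ga_k^{-1}y_k$ and $\ga_k^{-1}y_k'$ have the same limit. The points $\ga_k^{-1}\phi_{r_k}v_k$ and $\ga_k^{-1}\phi_{r_k}v_k'$ have the same $(x,b)$-coordinates, and hence also have the same limit. This is a contradiction. The second assertion is symmetric.
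\end{proof}

\begin{lemma}
The flow is mixing with respect to $m$.
\end{lemma}

\begin{proof}
Suppose not. By \cite[Lemma 1]{Bab}, there are a real $F\in C_c(\Ga\ba\cY)$, a non-constant $g\in L^2(m)$ and $r_k\to\infty$ such that $F\circ\phi_{r_k}$ and $F\circ\phi_{-r_k}$ both converge weakly to $g$. By the Banach--Saks theorem, suitable Ces\`aro means converge almost everywhere. Lemma \ref{lem.contract} then shows that $g$ agrees almost everywhere with a bounded function $g^+(x,b)$, and also with a bounded function $g^-(y,t)$.

Convolve along the flow with an approximate identity. We may thus assume that $g^\pm$ are continuous in their second variables, while $g$ is still non-constant. For almost every $(y,x)$, we then have $g^-(y,t)=g^+(x,t+G(y,x))$ for all $t$. By Fubini's theorem, for almost every $y$, the number
\[
G(y,x)-G(y',x)+G(y',x')-G(y,x')
\]
is a period of $g^-(y,\cdot)$ for almost every $(y',x,x')$. By continuity, it is a period whenever $y,y'\notin\{x,x'\}$.

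As $y'$ moves from $y$ to $x$ along an arc avoiding $x'$, this number varies continuously from $0$ to $-\infty$. Hence $g^-(y,\cdot)$ is constant. So $g$ is almost everywhere a function of $y$ alone, and also of $x$ alone. It is therefore constant, a contradiction.
\end{proof}

\subsection*{Proof of Proposition \ref{prop.equi}}
Let $\omega_1$ be a probability measure, absolutely continuous with respect to $\bar\nu$ with continuous density, and supported near $y$ and away from $\supp\varphi$. Let $\omega_2$ be a probability measure with continuous density on $[-\eta,\eta]$. Consider the image of $\omega_1\otimes\varphi\,\nu_{\theta,e}\otimes\omega_2$ under the map sending $(y',x,r')$ to the point with $(y,x,b)$-coordinates $(y',x,b(\mathsf n,x)+r')$. This measure has bounded, compactly supported density with respect to $m$.

By mixing, the integral of $F\circ\phi_r$ against it tends to $m(F)\nu_{\theta,e}(\varphi)$. By Lemma \ref{lem.contract}, the integrand is $F(\phi_{r+r'}(\mathsf n,x))+o(1)$. Finally, $F\circ\phi_{r'}\to F$ uniformly as $r'\to0$. Letting $\eta\to0$ completes the proof.
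\qed

\section{Minkowski content}

A continuum $K\subset T_x\RP$ at $x\in\La$ has a \emph{width} $w_x(K)$. This is the length of its orthogonal projection to the normal direction of $\ell_x$. In this section we prove the following general form of Theorem \ref{thm.anosov}(1).

\begin{theorem}\label{thm.shapes}
We have $s<2$, and there exists $c_0\in(0,\infty)$ with the following property. Let $W\subset\RP$ be open. Let $K_\e(z),K(z)\subset T_z\RP$ be continua containing $0$ and depending continuously on $z\in W$. Suppose that $K_\e\to K$ in the Hausdorff metric, locally uniformly on $W$, as $\e\to0$ (possibly along a sequence). Set
\[
E_\e:=\{z\in W:\exp_z(\e K_\e(z))\cap\La\ne\emptyset\}.
\]
Then, for every $\varphi\in C_c(W)$,
\[
\e^{s-2}\int_{E_\e}\varphi\,d\vol\to c_0\int\varphi(x)\,w_x(K(x))^{2-s}\,d\nu(x).
\]
\end{theorem}

\subsection*{Counting gaps}
Fix a chart $(\theta,e)$ at $y$. We identify $\RP-\ell_y$ with the affine plane $\{\theta=1\}$, equipped with the area form $|\det(z,\cdot,\cdot)|$. The curve $\La':=\La-\{y\}$ is closed in this plane. Lines parallel to $e$ are called \emph{vertical}. No line $\ell_x$ with $x\in\La'$ is vertical.

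We measure length on vertical lines in units of $e$. The area form then determines a measure $dL$ on the space of vertical lines. For $x\in\La'$, set
\[
g_\pm(x):=\inf\{u>0:x\pm ue\in\La'\}\in[0,\infty].
\]
Call a continuous function $w:[0,\infty]\to[0,1]$ \emph{admissible} if it vanishes near $0$. For $\varphi\in C_c(\La')$, define
\[
S^w_\e(\varphi):=\int\sum_{x\in\La'\cap L}\varphi(x)\sum_\pm w\bigl(g_\pm(x)/\e\bigr)\,dL .
\]

\begin{proposition}\label{prop.gaps}
For every admissible $w$ there exists $c(w)\in[0,\infty)$, independent of the chart, such that
\[
\lim_{\e\to0}\e^{s-1}S^w_\e(\varphi)=c(w)\,\nu_{\theta,e}(\varphi)\qquad(\varphi\in C_c(\La')).
\]
If $w(\infty)>0$, then $c(w)>0$.
\end{proposition}

Let $\cG_{\theta,e}$ denote the Radon measure $S^w_1$ on $\La'$. Directly from the definition,
\begin{equation}\label{Gscale}
\ga_*\cG_{\theta,e}=\cG_{\ga\theta,\ga e},\qquad\cG_{c\theta,e/c}=|c|^{-3}\cG_{\theta,e},\qquad\cG_{\theta,\e e}=\e S^w_\e .
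\end{equation}

\begin{lemma}\label{lem.cont}
The measure $\cG_{\theta,e}$ depends continuously on the chart, when tested against continuous functions with compact support in $\La-\{y\}$.
\end{lemma}

\begin{proof}
Let $(\theta_k,e_k)\to(\theta,e)$. Choose $h_k\to\mathrm{id}$ in $\SL(3,\R)$ carrying $(\theta_k,e_k)$ to $(\theta,e)$. We may then work in the fixed plane, with the curves $h_k\La$.

The horizontal coordinate is a continuous function on $\La'\simeq\R$, so it has only countably many local extreme values. Let $L$ be a vertical line at any other value. Every arc of $\La'$ around a point of $\La'\cap L$ has points on both sides of $L$. Hence every point of $\La'\cap L$ is a limit of points of $h_k\La\cap L$. Conversely, every limit in $L$ of such points lies in $\La'$.

It follows that the complementary intervals in $L$ converge, together with their endpoints. So the sum defining $\cG$ converges for almost every $L$. It is uniformly bounded, because $w$ vanishes near $0$. The lemma follows by dominated convergence.
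\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.gaps}]
For $x,x'\in\La'$, set
\[
q_{\mathsf n}(x,x'):=\left|\frac{\hat\ell_x(\hat x')\,\hat\ell_{x'}(\hat x)}{\hat\ell_x(\mathsf n\hat x)\,\hat\ell_{x'}(\mathsf n\hat x')}\right|^{1/2}.
\]
This function is continuous and $\Ga$-invariant, and $q_{\e\mathsf n}=q_{\mathsf n}/\e$. It vanishes exactly when $x=x'$. It tends to infinity as $x\to y$, locally uniformly in $(\mathsf n,x')$.

Put $k_{\mathsf n}:=\max\{1-q_{\mathsf n},0\}$. For $\chi\in C_c(\Ga\ba\cY)$ with $0\le\chi\le1$, define
\[
F_\chi(\mathsf n,x):=\int\frac{k_{\mathsf n}(x,x')\,\chi(\mathsf n,x')}{\int k_{\mathsf n}(x'',x')\,d\nu_{\theta,e}(x'')}\,d\cG_{\theta,e}(x').
\]
By \eqref{nuscale} and \eqref{Gscale}, this depends only on $(\mathsf n,x)$ and is $\Ga$-invariant. By Lemma \ref{lem.cont} and the properness of $q_{\mathsf n}$, it belongs to $C_c(\Ga\ba\cY)$. Fubini's theorem in the chart $(\theta,\e e)$ gives
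\begin{equation}\label{unfold}
\int\varphi(x)F_\chi(\e\mathsf n,x)\,d\nu_{\theta,e}(x)=\e^{s-1}S^w_\e\bigl(\varphi_\e\,\chi(\e\mathsf n,\cdot)\bigr),
\end{equation}
where $\varphi_\e(x')$ is an average of $\varphi$ over $\{x:q_{\mathsf n}(x,x')\le\e\}$. As $\e\to0$, we have $\varphi_\e\to\varphi$ uniformly, with supports in a fixed compact set $Q\subset\La'$.

Consider an arc $J_i$ of scale $\e$ which meets $Q$. By Lemma \ref{lem.shape}, the vertical lines meeting $J_i$ have measure $O(a_i)$, and each meets it in a set of diameter $O(\e)$. Such a set contains $O(1)$ points with $w(g_\pm/\e)\ne0$. So $J_i$ has $S^w_\e$-mass $O(a_i)$. By \eqref{arcs}, $\e^{s-1}S^w_\e(Q)\ll1$. Moreover, the arcs with $d(p_i,\Ga o)\ge R$ contribute $O(e^{-\kappa R})$ to this quantity.

Suppose now that $x\in J_i\cap Q$ and $d(p_i,\ga o)<R$. Then the geodesic $(y,x)$ passes within bounded distance of $\ga o$, and $b(\ga^{-1}(\e\mathsf n,x))$ is bounded by \eqref{time}. Hence $(\e\mathsf n,x)$ lies in a compact subset of $\Ga\ba\cY$ that does not depend on $\e$. Choose $\chi$ equal to $1$ on this subset. The right side of \eqref{unfold} is then $\e^{s-1}S^w_\e(\varphi)+O(e^{-\kappa R})+o(1)$. By Proposition \ref{prop.equi}, the left side tends to $m(F_\chi)\nu_{\theta,e}(\varphi)$. Letting $R\to\infty$ proves the convergence, with $c(w):=\sup_\chi m(F_\chi)<\infty$.

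Since $\La$ is not a line, the vertical lines meeting $\La'$ form a non-degenerate interval. Since $\La$ has empty interior, some open disc missing $\La$ lies over this interval. Thus a set of vertical lines of positive measure contains points $x\in\La'$ with $g_+(x)$ or $g_-(x)$ bounded below. If $w(\infty)>0$, it follows that $\cG_{\theta,\e e}\ne0$ for small $\e$. Then $F_\chi\ne0$ for some $\chi$, and $c(w)>0$ because $m$ has full support.
\end{proof}

\begin{corollary}\label{cor.vertical}
We have $s<2$. There exists $c_0\in(0,\infty)$, independent of the chart, such that for all $u_-<u_+$ and all compactly supported continuous $\varphi$ on the plane,
\[
\lim_{\e\to0}\e^{s-2}\int_{\La'-\e[u_-,u_+]e}\varphi=c_0\,(u_+-u_-)^{2-s}\,\nu_{\theta,e}(\varphi).
\]
\end{corollary}

\begin{proof}
Take $\varphi\ge0$ with $\nu_{\theta,e}(\varphi)>0$. Take an admissible $w$ vanishing on $[0,1]$ with $w(\infty)=1$. Then
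\[
\int_0^1S_\e^w(\varphi)\,d\e\le\int\sum_{x\in\La'\cap L}\varphi(x)\sum_\pm\min\{g_\pm(x),1\}\,dL<\infty,
\]
since the right side is bounded by a multiple of the area of a bounded region. By Proposition \ref{prop.gaps}, $\int_0^1\e^{1-s}\,d\e<\infty$. Thus $s<2$, and $|\La|=0$ by \eqref{arcs}.

By translating and rescaling $\e$, it suffices to treat $[u_-,u_+]=[-1,1]$. Up to a null set, $\La'+[-\e,\e]e$ is the disjoint union of the vertical segments of length $\min\{g_\pm(x)/2,\e\}$ issuing from the points $x\in\La'$. Put $w_0(g):=\min\{g/2,1\}$. The integral of $\varphi$ over this set is then $\e S^{w_0}_\e(\varphi)+o(\e^{2-s})$.

For $a>0$, choose an admissible $w_a\le w_0$ that agrees with $w_0$ on $[2a,\infty]$. The segments with $g_\pm\le2a\e$ lie within vertical distance $a\e$ of $\La'$. By \eqref{arcs}, replacing $w_0$ by $w_a$ therefore causes an error $O((a\e)^{2-s})$. Apply Proposition \ref{prop.gaps} and let $a\to0$. This proves the corollary, with $2^{2-s}c_0=\lim_{a\to0}c(w_a)$.
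\end{proof}

\subsection*{Proof of Theorem \ref{thm.shapes}}
The assertion is local near $\La$, and two charts cover $\La$. So we work in one chart, with affine coordinates $(a,u)$ in which $e=(0,1)$. After redefining $K_\e(z)$ by a change of coordinates, we have
\[
E_\e=\{z:(z+\e K_\e(z))\cap\La'\ne\emptyset\},
\]
and $K_\e(z)$ still converges locally uniformly to $K(z)$. For $x\in\La'$, let $\pi_x$ be the linear form that vanishes on the direction of $\ell_x$ and satisfies $\pi_x(e)=1$. We claim that, for the area of the chart,
\begin{equation}\label{chartlimit}
\e^{s-2}\operatorname{area}|_{E_\e}\to c_0\,|\pi_x(K(x))|^{2-s}\,d\nu_{\theta,e}(x).
\end{equation}

Fix $x_0\in\La'\cap W$ and $0<\eta<1$, and write $[u_-,u_+]:=\pi_{x_0}(K(x_0))$. Choose $L$ such that $B(0,L)$ contains $K(x_0)$ and $[u_--3,u_++3]e$. Let $z$ and $x\in\La'$ be close enough to $x_0$, and let $\e$ be small. Then $K_\e(z)\subset B(0,L)$, and the endpoints of the interval $\pi_x(K_\e(z))$ are within $\eta$ of $u_\pm$.

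Cover $\La$ by the arcs of scale $\eta'\e$. By Lemma \ref{lem.shape}, we may fix $\eta'>0$ so that every arc $J$ near $x_0$ lies in the band
\[
B_x:=\{z':|\pi_x(z'-x)|\le\eta\e\}\qquad\text{for each }x\in J .
\]
On each such arc, mark one leftmost and one rightmost point. Let $X_\e$ be the $C\e$-neighborhood of the marked points, where $C$ is a large constant. By \eqref{arcs}, $|X_\e|=o(\e^{2-s})$.

Let $z\notin X_\e$ be near $x_0$, and let $x\in J\cap B(z,L\e)$. The lines $\ell_x$ have bounded slope and $J\subset B_x$. So, for large $C$, the marked points of $J$ lie outside the strip $\{|a-a(z)|\le L\e\}$, on opposite sides of it. Thus a subarc of $J$ crosses this strip inside $B_x$. Consequently:
\begin{itemize}
\item[$(*)$] $J$ meets every continuum in the strip that has points both above and below $B_x$.
\end{itemize}

If $z\in E_\e$, take $x\in\La'\cap(z+\e K_\e(z))$. Then $\pi_x(x-z)\in\e[u_--\eta,u_++\eta]$. By $(*)$, the segment $z+\e[u_--3\eta,u_++3\eta]e$ meets $\La'$. Conversely, suppose that $z+\e[u_-+3\eta,u_+-3\eta]e$ meets $\La'$ at $x$. Then $z+\e K_\e(z)$ has points on both sides of $B_x$, and $(*)$ gives $z\in E_\e$. Hence, near $x_0$ and outside $X_\e$,
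\[
\La'-\e[u_-+3\eta,u_+-3\eta]e\ \subset\ E_\e\ \subset\ \La'-\e[u_--3\eta,u_++3\eta]e .
\]
The first set is understood to be empty if $u_+-u_-\le6\eta$.

By Corollary \ref{cor.vertical}, every limit point of the left side of \eqref{chartlimit} has a density with respect to $\nu_{\theta,e}$ near $x_0$. This density lies between $c_0(u_+-u_--6\eta)_+^{2-s}$ and $c_0(u_+-u_-+6\eta)^{2-s}$. Since $x_0$ and $\eta$ are arbitrary and $x\mapsto|\pi_x(K(x))|$ is continuous, \eqref{chartlimit} follows.

It remains to return to the round metric. At $x\in\La'$, we have
\[
d\vol=|\theta(\hat x)|^3\,d\operatorname{area},\qquad|\pi_x(K)|=\frac{w_x(K)}{|\theta(\hat x)|\,|\hat\ell_x(e)|}.
\]
Substituting these into \eqref{chartlimit} cancels the density of $\nu_{\theta,e}$ with respect to $\nu$. This proves the theorem.
\qed

\section{The Weyl--Berry law in higher rank}

We now prove Theorem \ref{thm.anosov}. If $\La$ has infinite length, then it is not a line, and Corollary \ref{cor.length} shows that the standing assumptions of Section \ref{sec.covers} hold. By Theorem \ref{thm.shapes}, $1<s<2$. Taking $K_\e(z)$ to be the unit disc gives part (1), with
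\[
\cM=2^{2-s}c_0 .
\]
Conversely, a rectifiable curve has $|\La_\e|\ll\e$. So the standing assumptions are in fact equivalent to $\La$ having infinite length.

For part (2), let $\beta$ be the planar Brownian loop at $0$ of duration one, with generator $\Delta$. Let $w(\beta)$ be the length of its projection to a line. Its distribution does not depend on the line.

\begin{proposition}\label{prop.heatanosov}
For $\Om=\RP-\La$ and every $\varphi\in C(\RP)$,
\[
\lim_{t\to0}t^{s/2}\int_\Om\varphi\,(p_{\RP}-p_\Om)(z,t)\,dz=\frac{c_0}{4\pi}\,\mathbb E\bigl[w(\beta)^{2-s}\bigr]\,\nu(\varphi).
\]
\end{proposition}

\begin{proof}
By a partition of unity, we may assume that $\varphi$ is supported in an open set carrying a continuous orthonormal frame. Put $t=\e^2$. Outside an event of probability $O(e^{-1/Ct})$, the Brownian loop at $z$ of duration $t$ stays in $B(z,1)$. It can then be written as $\exp_z(\e\beta_\e)$, where $\beta_\e$ is a loop in $\R^2$, read in the frame. On the exceptional event, set $\beta_\e=0$.

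By homogeneity, the law of $\beta_\e$ does not depend on $z$. As $\e\to0$, it converges to the law of $\beta$, and $\max|\beta_\e|$ has uniformly Gaussian tails. These are standard consequences of the small-time asymptotics and Gaussian bounds for the heat kernel; see \cite{Hsu}. Along any sequence $\e\to0$, Skorokhod's theorem lets us assume that $\beta_\e\to\beta$ uniformly, almost surely.

Let $E_\e$ be the random set of Theorem \ref{thm.shapes} associated to the image of $\beta_\e$. We have $p_{\RP}(z,t)\sim1/(4\pi t)$ and $|\La|=0$. By \eqref{loop} and Fubini's theorem, the expression in the proposition is therefore
\[
\frac{1+o(1)}{4\pi}\,\mathbb E\Bigl[\e^{s-2}\int_{E_\e}\varphi\,d\vol\Bigr]+o(1).
\]
By \eqref{arcs}, the quantity inside the expectation is $O(\max|\beta_\e|^{2-s})$, so it is uniformly integrable. By Theorem \ref{thm.shapes}, it converges almost surely to $c_0\int\varphi(x)\,w_x(\beta)^{2-s}\,d\nu(x)$. Taking expectations proves the proposition.
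\end{proof}

\subsection*{Proof of Theorem \ref{thm.anosov}(2)}
Let $\xi(q):=\frac12q(q-1)\pi^{-q/2}\Gam(q/2)\zeta(q)$, so that $\xi(q)=\xi(1-q)$. If $Z$ is the range of the standard one-dimensional Brownian bridge, then $\mathbb E[(\sqrt{2/\pi}\,Z)^q]=2\xi(q)$ by \cite{BPY}. Since $w(\beta)$ is distributed as $\sqrt2\,Z$, we get
\[
\mathbb E\bigl[w(\beta)^{2-s}\bigr]=2\pi^{1-s/2}\,\xi(s-1).
\]
The limit in Proposition \ref{prop.heatanosov} is therefore $2^{s-3}\pi^{-s/2}\xi(s-1)\,\cM\,\nu(\varphi)$.

Condition \eqref{tube} holds by \eqref{arcs}. Theorem \ref{thm.tauber} now gives
\[
\la^{-s/2}\mathfrak m_{\Om,\la}\to\frac{2^{s-3}\pi^{-s/2}\xi(s-1)}{\Gam(1+s/2)}\,\cM\,\nu .
\]
The coefficient equals $C_s$, because $\xi(s-1)=(s-2)\pi^{(1-s)/2}\Gam(\frac{s+1}2)\zeta(s-1)$. Finally, $|\Om|=2\pi$ and $W_2=1/(4\pi)$, which gives the formula for $N_\Om$.
\qed

\begin{thebibliography}{99}

\bibitem{Bab} M. Babillot, \emph{On the mixing property for hyperbolic systems}, Israel J. Math. 129 (2002).

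\bibitem{Bar} T. Barbot, \emph{Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010).

\bibitem{Ber} M. V. Berry, \emph{Distribution of modes in fractal resonators}, in Structural Stability in Physics, Springer, 1979.

\bibitem{BPY} P. Biane, J. Pitman and M. Yor, \emph{Probability laws related to the Jacobi theta and Riemann zeta functions, and Brownian excursions}, Bull. Amer. Math. Soc. 38 (2001).

\bibitem{BJ} C. Bishop and P. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997).

\bibitem{Bowd} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).

\bibitem{Bow} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979).

\bibitem{BCLS} M. Bridgeman, R. Canary, F. Labourie and A. Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. 25 (2015).

\bibitem{BC} J. Brossard and R. Carmona, \emph{Can one hear the dimension of a fractal?}, Comm. Math. Phys. 104 (1986).

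\bibitem{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson--Sullivan measures for relatively Anosov groups}, Math. Ann. 392 (2025).

\bibitem{DOP} F. Dal'Bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

\bibitem{DKO} S. Dey, D. M. Kim and H. Oh, \emph{Ahlfors regularity of Patterson--Sullivan measures of Anosov groups and applications}, arXiv:2401.12398.

\bibitem{FLV} J. Fleckinger, M. Levitin and D. Vassiliev, \emph{Heat equation on the triadic von Koch snowflake: asymptotic and numerical analysis}, Proc. London Math. Soc. 71 (1995).

\bibitem{FV} J. Fleckinger-Pell\'e and D. Vassiliev, \emph{An example of a two-term asymptotics for the ``counting function'' of a fractal drum}, Trans. Amer. Math. Soc. 337 (1993).

\bibitem{FL} R. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025).

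\bibitem{Hor} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem{Hsu} E. P. Hsu, \emph{Stochastic Analysis on Manifolds}, Amer. Math. Soc., 2002.

\bibitem{KK} M. Kesseb\"ohmer and S. Kombrink, \emph{Minkowski content and fractal Euler characteristic for conformal graph directed systems}, J. Fractal Geom. 2 (2015).

\bibitem{KO} D. M. Kim and H. Oh, \emph{Global shadow estimates and Hausdorff measure criteria in higher rank}, arXiv:2606.19779.

\bibitem{Kor} J. Korevaar, \emph{Tauberian Theory: A Century of Developments}, Springer, 2004.

\bibitem{Lal} S. Lalley, \emph{Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits}, Acta Math. 163 (1989).

\bibitem{Lap91} M. Lapidus, \emph{Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl--Berry conjecture}, Trans. Amer. Math. Soc. 325 (1991).

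\bibitem{Lap93} M. Lapidus, \emph{Vibrations of fractal drums, the Riemann hypothesis, waves in fractal media, and the Weyl--Berry conjecture}, in Ordinary and Partial Differential Equations IV, Longman, 1993.

\bibitem{LP93} M. Lapidus and C. Pomerance, \emph{The Riemann zeta-function and the one-dimensional Weyl--Berry conjecture for fractal drums}, Proc. London Math. Soc. 66 (1993).

\bibitem{LP96} M. Lapidus and C. Pomerance, \emph{Counterexamples to the modified Weyl--Berry conjecture on fractal drums}, Math. Proc. Cambridge Philos. Soc. 119 (1996).

\bibitem{LV} M. Levitin and D. Vassiliev, \emph{Spectral asymptotics, renewal theorem, and the Berry conjecture for a class of fractals}, Proc. London Math. Soc. 72 (1996).

\bibitem{LPX} J. Li, W. Pan and D. Xu, \emph{On the dimension of limit sets on $\mathbb P(\R^3)$ via stationary measures: the theory and applications}, arXiv:2311.10265.

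\bibitem{MV} S. Molchanov and B. Vainberg, \emph{On spectral asymptotics for domains with fractal boundaries}, Comm. Math. Phys. 183 (1997).

\bibitem{Mos} U. Mosco, \emph{Composite media and asymptotic Dirichlet forms}, J. Funct. Anal. 123 (1994).

\bibitem{OS} H. Oh and N. Shah, \emph{Equidistribution and counting for orbits of geometrically finite hyperbolic groups}, J. Amer. Math. Soc. 26 (2013).

\bibitem{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Saf} Yu. Safarov, \emph{Fourier Tauberian theorems and applications}, J. Funct. Anal. 185 (2001).

\bibitem{Sch} R. Schwartz, \emph{Pappus's theorem and the modular group}, Publ. Math. IH\'ES 78 (1993).

\bibitem{See} R. Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. 29 (1978).

\bibitem{Sim} D. Simmons, \emph{On interpreting Patterson--Sullivan measures of geometrically finite groups as Hausdorff and packing measures}, Ergodic Theory Dynam. Systems 36 (2016).

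\bibitem{SU} B. Stratmann and M. Urba\'nski, \emph{The box-counting dimension for geometrically finite Kleinian groups}, Fund. Math. 149 (1996).

\bibitem{SV} B. Stratmann and S. Velani, \emph{The Patterson measure for geometrically finite groups with parabolic elements, new and old}, Proc. London Math. Soc. 71 (1995).

\bibitem{Sul79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Sul84} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).

\bibitem{ZZ1} F. Zhu and A. Zimmer, \emph{Relatively Anosov representations via flows I: theory}, arXiv:2207.14737.

\bibitem{ZZ2} F. Zhu and A. Zimmer, \emph{Relatively Anosov representations via flows II: examples}, arXiv:2207.14738.

\end{thebibliography}

\end{document}
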